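\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\DD}{\mathcal D}
\newcommand{\WW}{\mathcal W}
\newcommand{\YY}{\mathcal Y}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Ornstein-Zernike decay beyond the cluster expansion]
{Ornstein-Zernike decay in classical fluids\\ beyond the cluster expansion}
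\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study continuum particles with a radial pair potential of finite range. Suppose that the system is strongly mixing, with finite inverse correlation length $m$. We prove that, for every $a<2m$, the pair correlation function is a finite sum of Ornstein-Zernike terms up to an error $O(e^{-ar})$. The same holds for a dense class of local observables, and $m$ itself is attained by such a term. The proof uses neither a small parameter nor a correlation inequality. It applies to hard spheres far outside the disc of convergence of the Mayer series, and to some potentials at all activities. Without any mixing assumption, we also show that every translation invariant Gibbs measure has a bounded direct correlation function, and that the error of the Percus-Yevick closure is positive definite.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

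The theory of simple fluids is organised around the equation
\begin{equation}\label{OZ}
h=c+\rho\, c*h
\end{equation}
of Ornstein and Zernike (OZ) \cite{OZ}, which links the pair correlation function $h$ at density $\rho$ to the direct correlation function $c$. Its best known consequence concerns large distances. If the singularities of $\hat h=\hat c/(1-\rho\hat c)$ nearest to the real axis are simple poles, then $h$ decays like $r^{-(d-1)/2}e^{-r/\xi}$, possibly multiplied by a cosine. Locating these poles is the standard way to classify the decay of correlations in liquids \cite{FW,ELHH}. The procedure rests on two assumptions: that $c$ exists, and that the leading singularities are poles.

Kuna and Tsagkarogiannis \cite{KT} constructed $c$ by a convergent density expansion, proved \eqref{OZ}, and showed that the error of the Percus-Yevick (PY) closure is of order $\rho^2$. They stress that such expansions are confined to the dilute gas, and they leave a treatment of denser fluids as an open problem. Here we address both assumptions without expanding. We obtain the following.
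\begin{enumerate}
\item At every density and temperature, each translation invariant Gibbs measure has a bounded direct correlation function. The error of the PY closure is a positive definite function.
\item In the whole regime of strong mixing, $\hat h$ is meromorphic in a strip of half-width $2m$, where $m$ is the inverse correlation length. The corresponding expansion of $h$ in OZ terms holds pointwise.
\item The same expansion holds for a dense class of local observables. If $m$ is finite, it is always the imaginary part of a pole. Thus the most slowly decaying correlations of a strongly mixing fluid are of OZ type.
\item For repulsive potentials these results hold up to the spectral threshold of \cite{KKO,GJ}, and $m$ is finite at almost every activity in that range. For hard spheres in $d=3$ the threshold is more than thirty times the classical bound on the radius of convergence of the Mayer series.
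\end{enumerate}
Items (2) and (3) are the main results. They have one limitation, which we state at once. We do not prove that the density couples to the slowest mode. For $h$ itself the conclusion is therefore an alternative: either $h$ has OZ asymptotics, or it decays at least twice as fast as the slowest correlations. We exclude the second case only at low density.

Earlier proofs of OZ decay are of two kinds. The first kind is perturbative. For continuum fluids at low density the argument was outlined by Abraham and Kunz \cite{AK}; for lattice systems see \cite{PL,BF,MZ}. The second kind covers a whole phase, and relies on a representation by paths or clusters with positive weights. Its main examples are the Ising and random cluster models, treated by Campanino, Ioffe and Velenik \cite{CIV,CIV2}; see \cite{LZ} for the OZ equation in continuum percolation. No such representation is available for hard spheres, whose correlations change sign. Beyond the cluster expansion, exponential upper bounds on the correlations of repulsive gases are known \cite{MP,GJ}, but we know of no result on the form of the decay. Some restriction on the range of the potential is needed, since OZ decay can fail for exponentially decaying interactions \cite{AIOV}.

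Our method is to study the transfer operator between parallel planes. A Poincar\'e inequality, applied twice, splits a function on a plane into a sum of local terms and a part which depends jointly on two distant places. The influences of two distant places propagate almost independently, so the second part decays at twice the rate. The local part is compact modulo translations. The picture of a two-particle threshold is borrowed from the HVZ theorem and from constructive field theory \cite{Sp}, where it is established at weak coupling. The passage from a norm inequality to discrete spectrum follows Doeblin and Fortet, see \cite{He}.

Section~\ref{sec:model} contains the model and the statements. Item (1) is proved in Section~\ref{sec:direct}. Section~\ref{sec:transfer} gives the key estimate on the transfer operator, from which items (2) and (3) are deduced in Section~\ref{sec:poles}. Item (4) is proved in Section~\ref{sec:rep}. In Section~\ref{sec:LST} we return to liquid state theory.

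\section{The model and the results}\label{sec:model}

Let $d\ge2$ and let $V:\R^d\to\R\cup\{\infty\}$ be a measurable radial pair potential with $V(x)=0$ for $|x|\ge1$. We assume that either $V\geq0$, or $V$ is bounded below and infinite near the origin. Hard spheres and square wells are examples. Fix an inverse temperature $\beta>0$ and an activity $z>0$, and put $f:=e^{-\beta V}-1$ and $C(\beta):=\int|f|$.

A locally finite set $\eta\subset\R^d$ is \emph{admissible} if no two of its points have infinite energy. On admissible configurations the Boltzmann factor
\begin{equation*}
e_x(\eta):=\exp\Big(-\beta\sum_{q\in\eta}V(x-q)\Big)
\end{equation*}
is bounded by a constant. We write $\mu_\La^\omega$ for the grand-canonical measure in a bounded set $\La$ with admissible boundary condition $\omega\subset\La^c$. A Gibbs measure $\mu$ is a probability measure with these conditional laws. It satisfies the equation of Georgii, Nguyen and Zessin \cite{NZ},
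\begin{equation}\label{GNZ}
\E\sum_{x\in\eta}\phi(x,\eta\setminus\{x\})=z\int\E[e_x\,\phi(x,\eta)]\,dx .
\end{equation}
Since $e_x$ is bounded, all these measures are dominated by one Poisson process. In particular, a bounded set $A$ is empty with probability at least $e^{-C|A|}$.

\subsection{The direct correlation function}

Let $\mu$ be translation invariant. By \eqref{GNZ}, the density, the cavity function $y$ and the pair correlation function are
\begin{equation}\label{defh}
\rho=z\,\E e_0,\qquad y(x)=\frac{\E[e_0e_x]}{(\E e_0)^2},\qquad h=e^{-\beta V}y-1 .
\end{equation}
We use the convention $\hat\varphi(k)=\int\varphi(x)e^{-ik\cdot x}dx$. The Fourier transform of $\delta+\rho h$ is a positive measure. The \emph{structure factor} $S(k)$ is the density of its absolutely continuous part. If $h\in L^2$, then $S=1+\rho\hat h$.

\begin{theorem}\label{thm1}
Let $z,\beta>0$ be arbitrary and let $\mu$ be a translation invariant Gibbs measure. There is a unique $c\in L^2(\R^d)$ such that $(1-\rho\hat c)S=1$ almost everywhere. It is bounded, and
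\begin{equation}\label{PY}
c=fy+d_{\rm PY},
\end{equation}
where $d_{\rm PY}$ is continuous and positive definite, vanishes at infinity, and satisfies $d_{\rm PY}(0)\le y(0)-1$. If $h\in L^2$, then \eqref{OZ} holds.
\end{theorem}

\begin{remark}\rm
The PY closure is the approximation $d_{\rm PY}=0$. The theorem contains a positive lower bound on $S$. Bounds of that type go back to Ginibre \cite{Gi}; see also \cite{DF}, whose proof is likewise based on \eqref{GNZ}.
\end{remark}

\subsection{Decay of correlations}

A \emph{cell} is a cube $j+[0,1)^d$ with $j\in\mathbb Z^d$, and a \emph{region} is a union of cells. By rescaling, a cell may be taken as large as we wish compared to the range of $V$. We write $D_xF(\eta):=F(\eta\cup\{x\})-F(\eta)$, and we set $D_xF:=0$ if the enlarged configuration is not admissible.

\begin{definition}\label{defmix}
The system is \emph{strongly mixing} if there are $C_0,\gamma_0>0$ such that, for all bounded regions $\Delta\subset\La$, all admissible $\omega,\omega'\subset\La^c$ and all bounded $F$,
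\begin{align}
\|\mu_\La^\omega-\mu_\La^{\omega'}\|_\Delta&\le C_0|\Delta|\,e^{-\gamma_0\dist(\Delta,\,\omega\triangle\omega')},\label{H1}\\
\Var_{\mu_\La^\omega}F&\le C_0\int_\La\mu_\La^\omega\big((D_xF)^2\big)\,dx .\label{H2}
\end{align}
Here $\|\cdot\|_\Delta$ is the total variation distance of the marginals on $\Delta$.
\end{definition}

These are continuum versions of the conditions of Dobrushin and Shlosman \cite{DS}; see \cite{BCC} for the relation between the two. They imply that there is a unique Gibbs measure $\mu$, which is then invariant under all isometries.

An \emph{observable} is a bounded function of the particles in a bounded set. We write $F_x$ for the translate of $F$ by $x$, and
\begin{equation*}
\Gamma_{F,G}(x):=\Cov(F,G_x).
\end{equation*}
The \emph{inverse correlation length} $m$ is the supremum of all $a$ such that $\Gamma_{F,G}(x)=O(e^{-a|x|})$ for all observables $F,G$. The rate $m_h$ is defined in the same way from $h$ alone. By \eqref{defh}, $m_h\ge m$.

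An observable is \emph{rotation-finite} if its images under $O(d)$ span a finite-dimensional space. Let $\DD$ be the class of observables $\int\varphi(x)F_x\,dx$, with $F$ rotation-finite and $\varphi\in C_c^\infty(\R^d)$ radial. By the Peter-Weyl theorem, an observable supported in a ball centred at the origin is an $L^2(\mu)$-limit of elements of $\DD$ supported in a slightly larger ball.

For $\im\kappa>0$ let $\YY_\kappa$ be the function with Fourier transform $(k\cdot k-\kappa^2)^{-1}$. For $d=3$ it is $e^{i\kappa r}/4\pi r$, where $r=|x|$. In general it is expressed by a Hankel function, and
\begin{equation}\label{hankel}
\partial_\kappa^j\YY_\kappa(x)=c_{\kappa,j}\,r^{j-(d-1)/2}e^{i\kappa r}\,(1+O(1/r)),\qquad c_{\kappa,j}\neq0 .
\end{equation}

\begin{theorem}\label{thm2}
Let the system be strongly mixing. Then $m>0$. If $m<\infty$, there is a set $\KK\subset\{\kappa\in\mathbb C: m\le\im\kappa<2m\}$ with the following properties for every $a<2m$.
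\begin{enumerate}
\item[(i)] The set $\KK_a:=\{\kappa\in\KK:\im\kappa\le a\}$ is finite, and as $|x|\to\infty$
\begin{equation}\label{main}
h(x)=\sum_{\kappa\in\KK_a}\ \sum_{j=0}^{n_\kappa}A_{\kappa,j}\,\partial_\kappa^j\YY_\kappa(x)+O(e^{-a|x|}),
\end{equation}
with finite $n_\kappa$ and constants $A_{\kappa,j}$.
\item[(ii)] For $F,G\in\DD$ the function $\Gamma_{F,G}$ has an expansion of the same form, in which the $A_{\kappa,j}$ are differential operators with constant coefficients.
\item[(iii)] The set $\KK$ contains a point with $\im\kappa=m$. There are $F,G\in\DD$ for which the terms with $\im\kappa=m$ are present, so that $\Gamma_{F,G}$ is not $O(e^{-b|x|})$ for any $b>m$.
\item[(iv)] The function $c$ decays exponentially. As functions of $|k|$, both $\hat h$ and $\hat c$ continue meromorphically to the strip $|\im k|<2m$. The poles of $\hat h$ in this strip are the zeros of $1-\rho\hat c$.
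\end{enumerate}
\end{theorem}

Keeping in \eqref{main} the non-zero terms with the smallest $\im\kappa$ and using \eqref{hankel}, we obtain:

\begin{corollary}\label{cor}
If the system is strongly mixing and $m_h<2m$, then
\begin{equation}\label{lead}
h(x)=\frac{r^{\nu}e^{-m_hr}}{r^{(d-1)/2}}\Big(\sum_{j=1}^J A_j\cos(q_jr+\theta_j)+O(1/r)\Big),
\end{equation}
where the finite sum is not identically zero and $\nu+1$ is the highest order of the leading poles.
\end{corollary}

For $V\geq 0$ let $z_{\rm spec}:=1/\sup_k\hat f(k)$, which is infinite if $\hat f\le0$. We use two known results, valid for $z<z_{\rm spec}$ uniformly over bounded volumes and over activity profiles bounded by $z$. The birth and death dynamics has a spectral gap \cite{KKO} (see also \cite{GJ}), which gives \eqref{H2}. Moreover, the marginals on $\Delta$ for two such profiles differ in total variation by at most $C|\Delta|e^{-\gamma s}$, where $s$ is the distance from $\Delta$ to the set on which the profiles differ \cite{GJ}. This gives \eqref{H1}, because a boundary condition only lowers the activity, within distance one. So \emph{a repulsive gas is strongly mixing for all $z<z_{\rm spec}$.}

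For hard spheres, $C(\beta)z_{\rm spec}$ is about $7.56$ for $d=2$ and $11.60$ for $d=3$, and it equals $(e/2+o(1))^{d/2}$ for large $d$ \cite{GJ}. For comparison, the classical condition for the Mayer series is $C(\beta)z<1/e$, and the series diverges for $C(\beta)z>1$ \cite{R}. If $-f$ is the normalised overlap volume of two equal balls, then $z_{\rm spec}=\infty$. The next result shows that the degenerate case $m=\infty$ is exceptional.

\begin{theorem}\label{thm3}
Let $V\ge0$ with $C(\beta)>0$.
\begin{enumerate}
\item[(i)] For small $z$ we have $m_h<2m<\infty$. Hence \eqref{lead} holds, and all the $q_j$ are non-zero.
\item[(ii)] For Lebesgue-almost every $z<z_{\rm spec}$ we have $m\le m_h<\infty$. Hence all conclusions of Theorem~\ref{thm2} hold.
\end{enumerate}
\end{theorem}

\section{The direct correlation function, proof of Theorem~\ref{thm1}}\label{sec:direct}

Consider the stationary random fields $X:=\rho^{-1}\sum_{q\in\eta}\delta_q$ and $Y(x):=e_x/\E e_0$. Their covariances are $\delta/\rho+h$ and $y-1$. By \eqref{GNZ} their cross-covariance is $e^{-\beta V}y-1=h$. Hence $M:=X-Y$ has covariance
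\begin{equation*}
\delta/\rho+h-2h+y-1=\delta/\rho-fy,
\end{equation*}
and the cross-covariance of $X$ and $M$ is $\delta/\rho$. The spectral measure of the pair $(X,M)$ is a positive semidefinite matrix. So is its density with respect to Lebesgue measure:
\begin{equation*}
\frac1\rho\begin{pmatrix}S&1\\1&1-\rho\widehat{fy}\end{pmatrix}\ge0\qquad\text{almost everywhere}.
\end{equation*}
Since $fy\in L^1\cap L^\infty$, it follows that $S$ is bounded below by a positive constant, and that
\begin{equation*}
\hat d_{\rm PY}:=\rho^{-1}\big(1-\rho\widehat{fy}-1/S\big)
\end{equation*}
is non-negative and bounded. The spectral density of $Y=X-M$ is
\begin{equation*}
\rho^{-1}\big(S-2+1-\rho\widehat{fy}\big)=\hat d_{\rm PY}+\rho^{-1}(S-2+1/S)\ \ge\ \hat d_{\rm PY}.
\end{equation*}
The spectral measure of $Y$ has total mass $(2\pi)^d(y(0)-1)$. Hence $\hat d_{\rm PY}\in L^1\cap L^\infty$, and its inverse transform $d_{\rm PY}$ is in $L^2$ and has the stated properties. The function $c:=fy+d_{\rm PY}$ satisfies $1-\rho\hat c=1/S$, and this equation determines it. If $h\in L^2$, the equation reads $\hat h=\hat c+\rho\hat c\hat h$, which is \eqref{OZ}. \qed

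\section{The transfer operator}\label{sec:transfer}

In this section and the next the system is strongly mixing. The letters $C,\gamma$ denote positive constants which may change from line to line. We write $\|\cdot\|$ for the norm of $L^2(\mu)$, and $L^2_0(\FF)$ for the $\FF$-measurable functions with mean zero. Points are written as $x=(t,\xi)\in\R\times\R^{d-1}$, and translates as $F_{t,\xi}$. The $\sigma$-algebra of the particles in a set $A$ is $\FF_A$. The symbols $\FF_{<s}$ and $\FF_{\ge s}$ refer to the half-spaces $\{t<s\}$ and $\{t\ge s\}$.

By \eqref{H1}, in every region $\La$, bounded or not, there is exactly one Gibbs measure $\mu_\La^\omega$ for each admissible $\omega$. It is tail trivial, it is a version of the conditional law of $\mu$, and it satisfies \eqref{H1}. It also satisfies \eqref{H2}, since the variance of a bounded function is the limit of its averaged conditional variances in increasing bounded subregions. The same is true for all translates of the grid. In particular we have the Markov property: the two sides of a slab of width one are conditionally independent given the slab. Conditioning on the support of $G$ in \eqref{H1} gives, for $F,G$ supported in $\Delta,\Delta'$,
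\begin{equation}\label{cov}
|\Cov_{\mu_\La^\omega}(F,G)|\le C|\Delta|\,\|F\|_\infty\|G\|_\infty\, e^{-\gamma\dist(\Delta,\Delta')}.
\end{equation}

\begin{lemma}\label{lemmix}
{\rm(a)} Let $W$ be a bounded region and $W'$ a region at distance $s\ge1$ from it. The joint law of the configurations in $W$ and $W'$ has a density $\Psi$ with respect to the product of the marginals, and $|\log\Psi|\le C|W|e^{-\gamma s}$.

{\rm(b)} If $B$ has diameter at most $\ell\ge1$ and $\E F=0$, then
\begin{equation*}
\int_{\R^{d-1}}\big\|\E[F\,|\,\FF_{B+(0,\xi)}]\big\|^2d\xi\le C\ell^{d-1}\|F\|^2 .
\end{equation*}
\end{lemma}

{\it Proof.}
(a) Reveal the cells $\Delta_1,\Delta_2,\dots$ of $W$ one at a time. Given the configuration $\sigma$ in $W'$ and the earlier cells, the density of a configuration $\omega_i$ in $\Delta_i$ is a factor independent of $\sigma$ times the conditional expectation of
\begin{equation*}
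g(\eta)=\mathbf 1\{\eta\cap\Delta_i=\varnothing\}\prod_{q\in\omega_i}e_q(\eta),
\end{equation*}
where $\eta$ is the part not yet revealed. The function $g$ is bounded by a constant, depends only on the cells next to $\Delta_i$ and on $\Delta_i$ itself, and equals one when these are empty. So its expectation is bounded below, and by \eqref{H1} a change of $\sigma$ alters it by a factor at most $1+Ce^{-\gamma s}$. Now multiply over $i$.

(b) Let $g_\xi$ be the conditional expectation in the integral. By (a),
\begin{equation*}
|\E g_\xi g_{\xi'}|\le\phi(\xi-\xi')\|g_\xi\|\|g_{\xi'}\|,\qquad \phi(\xi)=\min\{1,C\ell^de^{-\gamma(|\xi|-C\ell)}\},
\end{equation*}
and $\int\phi\le C\ell^{d-1}$. For a bounded set $Q$, the number $I=\int_Q\|g_\xi\|^2d\xi$ satisfies $I=\E[F\int_Qg_\xi\,d\xi]\le\|F\|(I\int\phi)^{1/2}$. \qed

\medskip

For an observable $G$ define
\begin{equation*}
[F]_G:=\Big(\int_{\R^{d-1}}|\Cov(F,G_{0,\xi})|^2d\xi\Big)^{1/2}.
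\end{equation*}
By Lemma~\ref{lemmix}(b), $[F]_G\le C\|G\|\|F\|$, where $C$ depends on the diameter of the support of $G$.

Let $\Sigma:=[-1,0)\times\R^{d-1}$ and $\HH:=L^2_0(\FF_\Sigma)$. The \emph{transfer operator} is
\begin{equation*}
T_tF:=\E[F_{t,0}\,|\,\FF_{<0}],\qquad F\in\HH,\ t\ge0 .
\end{equation*}
By the Markov property, $(T_t)$ is a contraction semigroup on $\HH$, and $\|T_{t+1}\|$ is the maximal correlation between $\FF_{<0}$ and $\FF_{\ge t}$. The semigroup commutes with translations in $\xi$. Put
\begin{equation*}
\bar m:=-\lim_{t\to\infty}t^{-1}\log\|T_t\| .
\end{equation*}
By isotropy, $\bar m\le m$. We shall see in Section~\ref{sec:poles} that $\bar m=m$. The key estimate is the following.

\begin{proposition}\label{key}
We have $\bar m>0$. If $\bar m<\infty$ and $a<2\bar m$, there are an integer $n$ and $\FF_{<1}$-measurable observables $G_1,\dots,G_M$ such that
\begin{equation}\label{LY}
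\big\|\E[F\,|\,\FF_{<0}]\big\|\le e^{-a(n+1)}\|F\|+\sum_{i=1}^M[F]_{G_i}\qquad\text{for all }F\in L_0^2(\FF_{\ge n}).
\end{equation}
\end{proposition}

The proof uses two lemmas, which are proved at the end of the section. Fix a large integer $n$ and let $\Sigma':=[n,n+1)\times\R^{d-1}$. Let $\omega$ and $\omega'$ be the configurations in $\{t<0\}$ and $\{t\ge n\}$. Let $\mu^\omega$ be the Gibbs measure in $\{t\ge0\}$ with boundary condition $\omega$, and write $\Cov^\omega$ and $\Var^\omega$ for its covariance and variance. Let $\nu$ be the Gibbs measure in $\{0\le t<n\}$ with boundary condition $\omega\cup\omega'$.

For the rest of this section, $e_u$ with $u\in\Sigma\cup\Sigma'$ is evaluated only on the particles in $\{0\le t<n\}$. Its expectations under $\mu^\omega$ and $\nu$ are bounded below. For $u\in\Sigma$ put
\begin{equation*}
\alpha_u:=\frac{e_u}{\mu^\omega(e_u)}-1 .
\end{equation*}
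In both lemmas either $b=0$, or $0<b<\bar m<\infty$; and $n$ is large enough, depending on $b$. The constants do not depend on $n$ or $R$.

\begin{lemma}\label{lemslab}
For almost all $(\omega,\omega')$ and all $u\in\Sigma$, $x\in\Sigma'$,
\begin{equation*}
|\Cov_\nu(e_u,e_x)|\le C\min\{e^{-\gamma|u-x|},e^{-bn}\}.
\end{equation*}
\end{lemma}

\begin{lemma}\label{lembessel}
Let $\vartheta_n:=n^{d-1}e^{-\max(b,\gamma)n}$. For almost all $\omega$, all bounded $\FF_{\ge n}$-measurable $F$ and all $R>0$,
\begin{align}
\int_\Sigma\Cov^\omega(F,\alpha_u)^2\,du&\le C\vartheta_n^2\Var^\omega F,\label{B1}\\
\iint_{u,v\in\Sigma,\ |u-v|>R}\Cov^\omega(F,\alpha_u\alpha_v)^2\,du\,dv&\le C(\vartheta_n^4+e^{-\gamma R})\Var^\omega F.\label{B2}
\end{align}
\end{lemma}

{\it Proof of Proposition~\ref{key}.}
We may assume that $F$ is bounded. Let $\Phi(\omega):=\mu^\omega(F)$, which depends only on the particles in $\Sigma$.

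\emph{Step 1: one derivative.} Adding a particle at $u\in\Sigma$ to $\omega$ multiplies $\mu^\omega$ by the density $1+\alpha_u$. Hence, when the addition is admissible, $D_u\Phi$ equals
\begin{equation*}
\Phi^u:=\mu^\omega(F\alpha_u)=\Cov^\omega(F,\alpha_u).
\end{equation*}
By \eqref{H2},
\begin{equation}\label{P1}
\|\Phi\|^2\le C\int_\Sigma\|\Phi^u\|^2du .
\end{equation}
Together with \eqref{B1} for $b=0$, this gives $\|T_{n+1}\|\le C\vartheta_n<1$ for large $n$. So $\bar m>0$.

\emph{Step 2: two derivatives.} Let $R$ be a large integer, and let $B_u$ be the union of the cells of $\Sigma$ within distance $R$ of $u$. Apply \eqref{H2} in the complement of $B_u$:
\begin{equation}\label{P2}
\|\Phi^u\|^2\le\big\|\E[F\alpha_u\,|\,\FF_{B_u}]\big\|^2+C\int_{v\in\Sigma,\ |v-u|>R}\|D_v\Phi^u\|^2dv .
\end{equation}
Let $\epsilon_{uv}:=\mu^\omega(\alpha_u\alpha_v)$. By \eqref{cov}, $|\epsilon_{uv}|\le Ce^{-\gamma|u-v|}\le1/2$ for $|u-v|>R$. Adding both $u$ and $v$ multiplies $\mu^\omega$ by $(1+\alpha_u)(1+\alpha_v)/(1+\epsilon_{uv})$. Therefore, when the addition of $v$ is admissible,
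\begin{equation*}
D_v\Phi^u=\frac{\Cov^\omega(F,\alpha_u\alpha_v)-\epsilon_{uv}(\Phi^u+\Phi^v)}{1+\epsilon_{uv}} .
\end{equation*}
Insert this in \eqref{P2} and \eqref{P1}, and use Lemma~\ref{lembessel} and $\E\Var^\omega F\le\|F\|^2$. We get
\begin{equation*}
\|\Phi\|^2\le C(\vartheta_n^4+e^{-\gamma R})\|F\|^2+C\int_\Sigma\big\|\E[F\alpha_u\,|\,\FF_{B_u}]\big\|^2du .
\end{equation*}
Choose $b\in(0,\bar m)$ with $2b>a$, then $n$ large, and then $R$ large. With $\delta:=\frac13e^{-a(n+1)}$ we obtain
\begin{equation}\label{P3}
\|\Phi\|\le\delta\|F\|+C\Big(\int_\Sigma\big\|\E[F\alpha_u\,|\,\FF_{B_u}]\big\|^2du\Big)^{1/2}.
\end{equation}

\emph{Step 3: the local part.} Let $\mathsf B_k:=[-1,1)\times[-R-k-3,R+k+3)^{d-1}$, and let $\xi$ be the transverse coordinate of $u$. The box $\mathsf B_k+(0,\xi)$ contains $B_u$ and the support of $e_u$. In the denominator of $\alpha_u$, delete from $\omega$ the particles outside this box, and telescope in $k$. By \eqref{H1} this gives $\alpha_u=\sum_{k\ge0}\alpha_u^k$, where $\alpha_u^k$ depends only on the box and $\|\alpha_u^k\|_\infty\le Ce^{-\gamma k}$. So the last term of \eqref{P3} is at most
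\begin{equation*}
C\sum_{k\ge0}e^{-\gamma k}\Big(\int\big\|\E[F\,|\,\FF_{\mathsf B_k+(0,\xi)}]\big\|^2d\xi\Big)^{1/2}.
\end{equation*}
By Lemma~\ref{lemmix}(b), the terms with $k>k_0$ contribute at most $\delta\|F\|$ if $k_0$ is large. The remaining terms are bounded by a constant times the integral for the single box $\mathsf B:=\mathsf B_{k_0}$.

Let $\mathsf S$ be the second layer of cells around $\mathsf B$. It is at distance one from $\mathsf B$ and separates it from $\{t\ge n\}$. By the Markov property, $\E[F|\FF_{\mathsf B}]$ is the image of $\E[F|\FF_{\mathsf S}]$ under the conditional expectation $L^2_0(\FF_{\mathsf S})\to L^2_0(\FF_{\mathsf B})$. By Lemma~\ref{lemmix}(a) this operator has a bounded kernel, so it is compact. Hence for each $\varepsilon>0$ there are finitely many bounded $G_i\in L^2_0(\FF_{\mathsf B})$ with
\begin{equation*}
\big\|\E[F|\FF_{\mathsf B}]\big\|^2\le\sum_i|\Cov(F,G_i)|^2+\varepsilon\big\|\E[F|\FF_{\mathsf S}]\big\|^2 .
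\end{equation*}
Translate this inequality by $(0,\xi)$ and integrate. By Lemma~\ref{lemmix}(b), the last term contributes at most $\delta\|F\|$ to \eqref{P3} if $\varepsilon$ is small. Multiplying the $G_i$ by a constant gives \eqref{LY}. \qed

\medskip

{\it Proof of Lemma~\ref{lemslab}.}
The first bound is \eqref{cov}. It implies the second if $b=0$, and also if $|u-x|\ge Kn$ with a large constant $K$. In the remaining case, choose a cube $Q\subset\R^{d-1}$ of the grid, of side at most $5Kn$, which contains the transverse coordinates of $u$ and $x$ at distance at least $Kn$ from its boundary.

Let $\mu'$ be $\mu$ conditioned on the restriction of $\omega\cup\omega'$ to $([-1,0)\cup[n,n+1))\times Q$. In the cylinder $[0,n)\times Q$, both $\mu'$ and $\nu$ are mixtures of Gibbs measures whose boundary conditions agree on the two end faces. By \eqref{H1}, the covariances of $e_u$ and $e_x$ under $\mu'$ and $\nu$ differ by at most $Ce^{-\gamma Kn}\le Ce^{-bn}$. It remains to bound $\Cov_{\mu'}(e_u,e_x)$.

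Let $W=[-1,1)\times Q$ and $W'=[n-1,n+1)\times Q$, and let $s=\lceil\log^2n\rceil$. Let $\phi_\sigma$ be the density, with respect to $\mu$ on $\FF_{\ge1+s}$, of $\mu$ conditioned on the configuration $\sigma$ in $W$. Define $\phi'_{\sigma'}$ on $\FF_{<n-1-s}$ in the same way from $W'$. By Lemma~\ref{lemmix}(a), both are at most $2$ for large $n$. By the Markov property, $\phi_\sigma$ depends only on the slab $\{1+s\le t<2+s\}$, and $\phi'_{\sigma'}$ only on the slab $\{n-2-s\le t<n-1-s\}$. Moreover, the configurations in $W$ and $W'$ are independent given $\{1+s\le t<n-1-s\}$. So their joint density is $\Psi(\sigma,\sigma')=\E[\phi_\sigma\phi'_{\sigma'}]$, and
\begin{equation*}
|\Psi-1|=|\Cov(\phi_\sigma,\phi'_{\sigma'})|\le4\|T_{n-3s}\|\le e^{-bn}
\end{equation*}
for large $n$. The measure $\mu'$ is obtained by conditioning on a part of $W$ and a part of $W'$. Under it, the remaining parts have a density $1+O(e^{-bn})$ with respect to a product measure. The function $e_u$ depends on the first of them and $e_x$ on the second. Hence $|\Cov_{\mu'}(e_u,e_x)|\le Ce^{-bn}$. \qed

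\medskip

{\it Proof of Lemma~\ref{lembessel}.}
Fix $\omega$. In this proof $\|\cdot\|_\omega$ is the norm of $L^2(\mu^\omega)$. Since $F$ depends only on $\omega'$, we may replace $\alpha_u$ and $\alpha_u\alpha_v$ in the covariances by their conditional expectations
\begin{equation*}
\bar\alpha_u:=\nu(\alpha_u),\qquad\nu(\alpha_u\alpha_v)=\bar\alpha_u\bar\alpha_v+\chi_{uv},\qquad\chi_{uv}:=\Cov_\nu(\alpha_u,\alpha_v).
\end{equation*}
These are functions of the particles in $\Sigma'$. For an admissible addition of $x\in\Sigma'$ we have $D_x\bar\alpha_u=\Cov_\nu(\alpha_u,e_x)/\nu(e_x)$. By Lemma~\ref{lemslab},
\begin{equation*}
|D_x\bar\alpha_u|\le\vartheta(u,x):=C\min\{e^{-\gamma|u-x|},e^{-bn}\}.
\end{equation*}
Since $|u-x|\ge n$, the supremum of $\vartheta$ and its integrals over $u$ and over $x$ are at most $C\vartheta_n$.

Let $w\in L^2(\Sigma)$ have compact support. By \eqref{H2} and the Schur test,
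\begin{equation}\label{dual1}
\Big\|\int w(u)\bar\alpha_u\,du\Big\|_\omega^2\le C\int_{\Sigma'}\Big(\int|w(u)|\vartheta(u,x)\,du\Big)^2dx\le C\vartheta_n^2\|w\|_2^2 .
\end{equation}
Here we used $\mu^\omega(\bar\alpha_u)=0$. This is the dual form of \eqref{B1}.

Now let $w\in L^2(\Sigma^2)$ have compact support in $\{|u-v|>R\}$. For \eqref{B2} we must bound the variance of $\iint w\,(\bar\alpha_u\bar\alpha_v+\chi_{uv})$. We use \eqref{H2} and
\begin{equation*}
D_x(\bar\alpha_u\bar\alpha_v)=(D_x\bar\alpha_u)\bar\alpha_v+\bar\alpha_u(D_x\bar\alpha_v)+(D_x\bar\alpha_u)(D_x\bar\alpha_v).
\end{equation*}
Put $Z_u:=\int w(u,v)\bar\alpha_v\,dv$. By the Schur test and \eqref{dual1}, the first term contributes at most
\begin{equation*}
C\int_{\Sigma'}\Big(\int\vartheta(u,x)\|Z_u\|_\omega\,du\Big)^2dx\le C\vartheta_n^2\int\|Z_u\|_\omega^2\,du\le C\vartheta_n^4\|w\|_2^2 .
\end{equation*}
The second term is symmetric to the first. By the Cauchy-Schwarz inequality the third contributes at most
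\begin{equation*}
C\vartheta_n^2\iint w(u,v)^2\int_{\Sigma'}\vartheta(u,x)\vartheta(v,x)\,dx\,du\,dv\le C\vartheta_n^4\|w\|_2^2 .
\end{equation*}
Finally, $|D_x\chi_{uv}|\le Ce^{-\gamma|u-v|}$ by \eqref{cov}, and $|D_x\chi_{uv}|\le Ce^{-\gamma\min(|x-u|,|x-v|)}$ by \eqref{H1}. A weighted geometric mean gives $|D_x\chi_{uv}|\le Ce^{-\gamma|u-v|-\gamma|x-u|}$, with a smaller $\gamma$. So $\chi$ contributes at most $Ce^{-\gamma R}\|w\|_2^2$. \qed

\section{The poles, proof of Theorem~\ref{thm2}}\label{sec:poles}

By Proposition~\ref{key}, $m\ge\bar m>0$. If $m<\infty$ then $\bar m<\infty$, which we assume from now on. We prove the theorem with $\bar m$ in place of $m$. Part (iii) then shows that $m\le\bar m$, so that the two numbers agree.

Let $F,G$ be observables of mean zero, supported in the open ball of radius $\ell\in\mathbb N$ centred at the origin. Put
\begin{equation*}
F':=\E[F_{-\ell,0}\,|\,\FF_{\ge-1}],\qquad G':=\E[G_{\ell-1,0}\,|\,\FF_{<0}].
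\end{equation*}
By the Markov property $F',G'\in\HH$, and for $t\ge t_0:=2\ell-1$
\begin{equation}\label{repr}
\Gamma_{F,G}(t,\xi)=\E\big[F'\,(T_{t-t_0}G')_{0,\xi}\big].
\end{equation}
For a function $\varphi$ on $\R^d$ we write $\tilde\varphi(t,p):=\int\varphi(t,\xi)e^{-ip\cdot\xi}d\xi$. We treat zero and large transverse momenta separately.

\begin{lemma}\label{lemzero}
There is a set $\KK\subset\{\bar m\le\im\kappa<2\bar m\}$ such that, for each $a<2\bar m$, the set $\KK_a$ is finite and
\begin{equation*}
\tilde\Gamma_{F,G}(t,0)=\sum_{\kappa\in\KK_a}\pi_\kappa(t)e^{i\kappa t}+O(e^{-at}),\qquad t\ge0 .
\end{equation*}
Here $\pi_\kappa$ is a polynomial of degree at most $n_\kappa$, where $n_\kappa$ does not depend on $F,G$. Its coefficients and the constant in the error term are at most $C_{\ell,a}\|F\|_\infty\|G\|_\infty$.
\end{lemma}

{\it Proof.}
Let $\WW$ be the space of bounded $F\in\HH$ which are approximated in $L^\infty$, with an error exponentially small in $R$, by functions of the particles with $|\xi|\le R$. By \eqref{H1}, $\WW$ is invariant under $T_t$ and contains $F'$ and $G'$. For $F,G\in\WW$ the covariance of $F$ and $G_{0,\xi}$ decays exponentially. Let $F^Q:=\int_QF_{0,\xi}\,d\xi$ for a cube $Q$. Then
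\begin{equation*}
\langle F,G\rangle_0:=\int\E[\overline F\,G_{0,\xi}]\,d\xi=\lim_{Q\uparrow\R^{d-1}}|Q|^{-1}\,\E[\overline{F^Q}G^Q]
\end{equation*}
is a semi-inner product. Let $\HH_0$ be the associated complex Hilbert space. Since $T_t(F^Q)=(T_tF)^Q$, the semigroup acts on $\HH_0$ with norm at most $\|T_t\|$. It is strongly continuous, because
\begin{equation*}
\|T_tF-F\|_0^2\le2\|F\|_0^2-2\operatorname{Re}\int\E[\overline F\,F_{t,\xi}]\,d\xi\longrightarrow0\qquad(t\to0)
\end{equation*}
by dominated convergence.

Apply \eqref{LY} to $(F^Q)_{n+1,0}$, divide by $|Q|^{1/2}$ and let $Q$ grow. This gives
\begin{equation*}
\|T_{n+1}F\|_0\le e^{-a(n+1)}\|F\|_0+\sum_i|L_i(F)|,\qquad L_i(F):=\int\Cov\big(F_{n+1,0},(G_i)_{0,\xi}\big)\,d\xi .
\end{equation*}
The same limit applied to $[F]_{G_i}\le C\|F\|$ shows that the $L_i$ are bounded on $\HH_0$. So $T_{n+1}$ has norm at most $e^{-a(n+1)}$ on a closed subspace of finite codimension. As $a<2\bar m$ is arbitrary, the essential growth bound of the semigroup on $\HH_0$ is at most $-2\bar m$.

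We now use the structure theorem for such semigroups \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}. For $a<2\bar m$, the spectrum of the generator in $\{\operatorname{Re}\lambda\ge-a\}$ consists of finitely many eigenvalues $\lambda=i\kappa$ of finite algebraic multiplicity. On the complementary spectral subspace, $T_t$ has norm $O(e^{-at})$. By \eqref{repr}, $\tilde\Gamma_{F,G}(t,0)=\langle F',T_{t-t_0}G'\rangle_0$. Finally $\|F'\|_0\le C_\ell\|F\|_\infty$ by \eqref{cov}, since conditional expectation contracts $\|F^Q\|$, and likewise for $G'$. \qed

\begin{lemma}\label{lemhigh}
For each $a<2\bar m$ there is $p_0$ such that $\int_{|p|>p_0}|\tilde\Gamma_{F,G}(t,p)|\,dp=O(e^{-at})$.
\end{lemma}

{\it Proof.}
Let $\Pi$ be the spectral projection of the group of transverse translations onto $\{|p|>p_0\}$. It commutes with $T_t$. Take \eqref{LY} with some $a'\in(a,2\bar m)$. For $w\in L^2(\R^{d-1})$,
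\begin{equation*}
\Big\|\Pi\int w(\xi)(G_i-\E G_i)_{0,\xi}\,d\xi\Big\|^2\le\|w\|_2^2\sup_{|p|>p_0}\tilde\Gamma_{G_i,G_i}(0,p).
\end{equation*}
The supremum tends to zero as $p_0\to\infty$, by the Riemann-Lebesgue lemma. By duality, $[H]_{G_i}\le o(1)\|H\|$ whenever $\Pi H=H$. So \eqref{LY} gives $\|T_{n+1}\Pi\|\le e^{-a(n+1)}$ for large $p_0$, and hence $\|T_t\Pi\|\le Ce^{-at}$. By \eqref{repr}, the integral in the lemma is, up to a constant, the total variation of a spectral measure of the pair $F'$, $T_{t-t_0}\Pi G'$. \qed

\medskip

{\it Proof of Theorem~\ref{thm2}(i).}
Choose $a'\in(a,2\bar m)$ with $\KK_{a'}=\KK_a$. For $|x|\ge1$ we have $h=y-1=\Gamma_{e_0,e_0}/(\E e_0)^2$, which is radial and continuous. For $t>0$,
\begin{equation}\label{Ytilde}
\tilde\YY_\kappa(t,p)=\frac{i\,e^{it\sqrt{\kappa^2-p^2}}}{2\sqrt{\kappa^2-p^2}},\qquad\im\sqrt{\kappa^2-p^2}>0 .
\end{equation}
At $p=0$, the derivatives of this function in $\kappa$ span all polynomials times $e^{i\kappa t}$. By Lemma~\ref{lemzero} we can therefore choose the $A_{\kappa,j}$ so that the radial function
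\begin{equation*}
\varphi:=h-\sum_{\kappa\in\KK_a}\sum_jA_{\kappa,j}\,\partial_\kappa^j\YY_\kappa
\end{equation*}
satisfies $\tilde\varphi(t,0)=O(e^{-a't})$.

For a radial function which decays exponentially, $\tilde\varphi(\cdot,0)$ determines $\tilde\varphi(\cdot,p)$:
\begin{equation}\label{trans}
\tilde\varphi(t,p)=\tilde\varphi(t,0)-|p|\int_0^\infty J_1(|p|s)\,\tilde\varphi\big(\sqrt{t^2+s^2},0\big)\,ds ,
\end{equation}
where $J_1$ is the Bessel function. In polar coordinates \eqref{trans} reduces to the statement that the average of $e^{-ip\cdot\xi}$ over $|\xi|=r$ equals
\begin{equation*}
1-r^{3-d}\int_0^r(r^2-s^2)^{(d-3)/2}\,|p|J_1(|p|s)\,ds .
\end{equation*}
This holds because both expressions have the power series $\sum_k\frac{\Gamma(\lambda)(-p^2r^2/4)^k}{k!\,\Gamma(\lambda+k)}$, with $\lambda=\frac{d-1}2$ and $\Gamma$ Euler's function.

Since $|J_1|\le1$, \eqref{trans} gives $|\tilde\varphi(t,p)|\le C(1+|p|t)e^{-a't}$. So the integral of $|\tilde\varphi(t,p)|$ over $|p|\le p_0$ is $O(e^{-at})$ for each $p_0$. If $p_0$ is large, the integral over $|p|>p_0$ is also $O(e^{-at})$, by Lemma~\ref{lemhigh} and \eqref{Ytilde}. Fourier inversion at $\xi=0$ gives $\varphi(t,0)=O(e^{-at})$, which is \eqref{main}. \qed

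\medskip

{\it Proof of Theorem~\ref{thm2}(ii).}
First let $F,G$ be rotation-finite. The rotations of $\Gamma_{F,G}$ span a finite-dimensional space. So there are finitely many homogeneous harmonic polynomials $P_l$, orthonormal on the unit sphere, such that
\begin{equation*}
\hat\Gamma_{F,G}(k)=\sum_lP_l(k)\,\psi_l(k\cdot k),\qquad
\psi_l(\zeta^2)=\zeta^{-\deg P_l}\int_{|\theta|=1}\hat\Gamma_{F,G}(\zeta\theta)P_l(\theta)\,d\theta .
\end{equation*}
The $\psi_l$ are analytic at the origin, since $P_l$ is orthogonal to polynomials of lower degree. The function $\zeta\mapsto\hat\Gamma_{F,G}(\zeta\theta)$ is the Fourier transform of the integrals of $\Gamma_{F,G}$ over the planes normal to $\theta$. Apply Lemma~\ref{lemzero}, with $a'$ as above, to the rotated observables, for the directions $\theta$ and $-\theta$. It shows that this function is meromorphic in $|\im\zeta|\le a$, with poles in $\pm\KK_a$, and bounded away from the poles, uniformly in $\theta$. Hence
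\begin{equation}\label{psi}
\psi_l(\zeta^2)=\sum_{\kappa\in\KK_a}\sum_{j=0}^{n_\kappa}\frac{B_{l,\kappa,j}}{(\zeta^2-\kappa^2)^{j+1}}+\psi_l^*(\zeta^2),
\end{equation}
where $\psi_l^*(\zeta^2)$ is bounded and analytic for $|\im\zeta|\le a$. For $k\in\mathbb C^d$ we have $|\im\sqrt{k\cdot k}|\le|\im k|$. So $\sum_lP_l(k)\psi_l^*(k\cdot k)$ is analytic and polynomially bounded in the tube $|\im k|\le a$.

Passing from $F,G$ to elements of $\DD$ convolves $\Gamma_{F,G}$ with a radial $\varphi\in C_c^\infty$. Its transform $\hat\varphi(k)=\phi(k\cdot k)$ is entire and decays rapidly in the tube. By a shift of contour, the $\psi_l^*$ then contribute $O(e^{-a|x|})$. The rational part of \eqref{psi} contributes a combination of the functions $P_l(-i\nabla)\partial_\kappa^j(\varphi*\YY_\kappa)$. For large $|x|$ the mean value property of the Helmholtz equation gives $\varphi*\YY_\kappa=\phi(\kappa^2)\YY_\kappa$. \qed

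\medskip

{\it Proof of Theorem~\ref{thm2}(iii).}
Suppose that for some rotation-finite pair a coefficient $B_{l,\kappa,j}$ with $\im\kappa=\bar m$ is non-zero. Choose $\varphi$ so concentrated that $\phi(\kappa^2)\ne0$. The resulting pair in $\DD$ has a transform with a pole at distance $\bar m$ from $\R^d$. Its covariance is therefore not $O(e^{-b|x|})$ for any $b>\bar m$, and (iii) follows.

Suppose instead that all these coefficients vanish. Since $\KK$ is discrete, the proof of (ii) gives $b\in(\bar m,2\bar m)$ such that
\begin{equation}\label{fast}
\Gamma_{F,G}(x)=O(e^{-b|x|})\qquad\text{for all }F,G\in\DD .
\end{equation}
We derive a contradiction. Fix $\bar m<b'<b<a<2\bar m$, and take $n$ and the $G_i$ from Proposition~\ref{key}. For $F\in L_0^2(\FF_{\ge0})$ let $N_F(t):=\|\E[F_{t,0}|\FF_{<0}]\|$. For $t\ge n+1$, \eqref{LY} applied to $\E[F_{t,0}|\FF_{<n+1}]$ gives
\begin{equation*}
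N_F(t)\le e^{-a(n+1)}N_F(t-n-1)+\sum_i[F_{t,0}]_{G_i}.
\end{equation*}
Approximate the $G_i$ in $L^2$ by $G_i'\in\DD$, all supported in a ball of fixed radius $\ell$. By Lemma~\ref{lemmix}(b), for $t\geq\ell$ we have $[F_{t,0}]_{G_i-G_i'}\le C_\ell\|G_i-G_i'\|N_F(t-\ell)$. So for any $\varepsilon>0$ we can arrange that
\begin{equation*}
N_F(t)\le e^{-a(n+1)}N_F(t-n-1)+\varepsilon N_F(t-\ell)+\sum_i[F_{t,0}]_{G_i'} .
\end{equation*}
Choose $\varepsilon$ with $e^{-(a-b')(n+1)}+\varepsilon e^{b'\ell}<1$. Induction on $t$ then shows:
\begin{equation}\label{boot}
\text{if }\|F\|\le A\text{ and }[F_{t,0}]_{G_i'}\le Ae^{-b't}\text{ for all }i\text{ and }t\geq0,\text{ then }N_F(t)\le CAe^{-b't}.
\end{equation}

We use \eqref{boot} twice. Let $H\in\DD$ be the mirror image of $G_j'-\E G_j'$ in the plane $t=0$, and let $F=\int w(\xi)H_{\ell,\xi}\,d\xi$ with $\|w\|_2=1$. By \eqref{fast} and Young's inequality, the hypothesis of \eqref{boot} holds with $A$ independent of $w$. Reflecting the conclusion gives
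\begin{equation*}
\Big\|\E\Big[\int w(\xi)(G_j'-\E G_j')_{0,\xi}\,d\xi\ \Big|\ \FF_{\ge t}\Big]\Big\|\le Ce^{-b't}.
\end{equation*}
By duality, $[F_{t,0}]_{G_j'}\le C\|F\|e^{-b't}$ for \emph{every} $F\in L^2_0(\FF_{\ge0})$. Now \eqref{boot} gives $\|T_t\|\le Ce^{-b't}$, which contradicts $b'>\bar m$. \qed

\medskip

{\it Proof of Theorem~\ref{thm2}(iv).}
By \eqref{main}, $\hat h$ is the sum of a rational function of $k\cdot k$ and a function analytic in $|\im k|<a$, for each $a<2m$. By Theorem~\ref{thm1}, $S=1+\rho\hat h$ is bounded below on $\R^d$. It tends to one at infinity, uniformly in a thin tube around $\R^d$, so it has no zeros in a thinner tube. Wiener's lemma in the algebra $L^1(e^{\varepsilon|x|}dx)$ shows that $c$ belongs to this algebra for small $\varepsilon$. Then $c=h-\rho\,c*h$ decays exponentially. The remaining claims follow from $(1-\rho\hat c)(1+\rho\hat h)=1$. \qed

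\section{Repulsive potentials, proof of Theorem~\ref{thm3}}\label{sec:rep}

By rescaling we may assume that the essential support of $f$ has radius exactly one.

\medskip

{\it Proof of Theorem~\ref{thm3}(i).}
By disagreement percolation \cite{HH,BL}, $|\Gamma_{F,G}(x)|$ is bounded by a constant times the probability that a Poisson process of intensity $z$ joins the two supports by a chain with steps shorter than one. Such a chain has at least $|x|-O(1)$ points. Hence $m\ge\log(1/z)-C$. Also $\rho/z\to1$ as $z\to0$.

For an upper bound on $m_h$ we use \cite{KT}. For small $\rho$ one has $c=f+\sum_{j\ge1}\rho^jc_j$ with $\|c_j\|_1\le C^{j+1}$, where $c_j$ is a sum over two-connected graphs with two fixed vertices and $j$ integrated ones. Such a graph contains two internally disjoint paths between the fixed vertices. So $c_j$ is supported in $|x|\le1+j/2$. For $|\im k|\le\frac54\log(1/\rho)$ it follows that $\hat c$ is analytic, and
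\begin{equation}\label{cf}
\rho\,|\hat c(k)-\hat f(k)|\le\sum_{j\ge1}C^{j+1}\rho^{3j/8-1/4}\longrightarrow0\qquad(\rho\to0).
\end{equation}
Define $q$ by $\rho\int|f(t,\xi)|e^{qt}dt\,d\xi=1$. As $\rho\to0$ we have $q\sim\log(1/\rho)$, and the probability measure $\rho|f|e^{qt}$ concentrates at $t=1$. Therefore
\begin{equation*}
1-\rho\hat c\big(i(q+w)\big)\longrightarrow1+e^w
\end{equation*}
locally uniformly in $w\in\mathbb C$. By Hurwitz's theorem, $1-\rho\hat c$ has a zero near $w=i\pi$. This is a pole of $\hat h$. Thus $m\le m_h\le(1+o(1))\log(1/\rho)<2m$. On the imaginary axis $-\hat f>0$, so by \eqref{cf} the function $1-\rho\hat c$ has no zero there within the strip. Hence the $q_j$ are non-zero. \qed

\medskip

For part (ii) we need analyticity in the activity. That strong mixing implies analyticity is a principle of \cite{DS}, carried over to the continuum in \cite{GJ}. We include a proof of the form we use.

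\begin{lemma}\label{lemanal}
Each $z<z_{\rm spec}$ is the centre of a complex disc on which the functions $\Gamma_{e_0,e_0}(x)$ are analytic in the activity and bounded, uniformly in $x$.
\end{lemma}

{\it Proof.}
Let $Z_\La^\omega(\zeta)$ and $\langle\cdot\rangle_\zeta$ be the partition function and the expectation at complex activity $\zeta$. Fix a large $\ell$, put $\varepsilon=\ell^{-d}$, and let $|\zeta-z|<r$, with $r$ small depending on $\ell$. We prove the following by induction on $|\La|$, for bounded regions $\La$ and all $\omega$:
\begin{equation*}
Z_\La^\omega(\zeta)\ne0,\qquad|\langle g\rangle_\zeta-\langle g\rangle_z|\le\varepsilon,
\end{equation*}
for every function $0\le g\le1$ of the configuration in at most $2\cdot3^d$ cells of $\La$.

Let $\La'$ consist of the cells of $\La$ within maximum-norm distance $\ell$ of these cells, and let $A$ be the layer of cells of $\La\setminus\La'$ adjacent to $\La'$. Then $|A|\le C\ell^{d-1}$. In $\La'$ the partition function and the expectations are continuous in $\zeta$ at $z$, uniformly in the boundary condition. This settles the case $A=\varnothing$, in which $Z_\La^\omega$ factorises.

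Otherwise, the weight of a configuration $\sigma$ in $A$ is $\zeta^{|\sigma|}Z_{\La\setminus A}^{\omega\cup\sigma}(\zeta)$ times a Boltzmann factor. Add the cells of $\sigma$ one at a time. Then $Z_{\La\setminus A}^{\omega\cup\sigma}/Z_{\La\setminus A}^\omega$ becomes a product of $|A|$ expectations in the smaller region $\La\setminus A$. Each is the expectation of a function $\prod_qe_q$ of the kind allowed, and is bounded below at $\zeta=z$. By induction, the product differs from its value at $z$ by a factor $1+O(\varepsilon\ell^{d-1})$. By Poisson domination, the mean of $|(\zeta/z)^{|\sigma|}-1|$ at activity $z$ tends to zero with $r$. So $Z_\La^\omega(\zeta)\ne0$, and the complex law of $\sigma$ has total variation at most $2$.

Given $\sigma$, the expectation of $g$ is taken in $\La'$. By \eqref{H1} and continuity, it differs by at most $Ce^{-\gamma\ell}+o(1)$ from a number which depends on neither $\sigma$ nor $\zeta$, where $o(1)\to0$ with $r$. This closes the induction. Now take $g=e_0$, $e_x$ and $e_0e_x$, let $\La\uparrow\R^d$, and apply Vitali's theorem. \qed

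\medskip

{\it Proof of Theorem~\ref{thm3}(ii).}
Let $0<z_1<z_2<z_{\rm spec}$, with $z_1$ so small that (i) applies. By Lemma~\ref{lemanal}, the functions
\begin{equation*}
v_R(\zeta):=R^{-1}\log\sup_{|x|\ge R}|\Gamma_{e_0,e_0}(x;\zeta)|,\qquad R\in\mathbb N,
\end{equation*}
are subharmonic and uniformly bounded above on a connected complex neighbourhood of $[z_1,z_2]$. Suppose that $m_h=\infty$ on a subset of $[z_1,z_2]$ of positive measure. There $v_R\to-\infty$, and by Egorov's theorem the convergence is uniform on a compact set of positive measure. Such a set has positive harmonic measure. The two-constants theorem then gives $v_R(z_1)\to-\infty$, which contradicts (i). \qed

\section{Applications to liquid state theory}\label{sec:LST}

The function $d_{\rm PY}$ in \eqref{PY} is the term which the PY closure discards. In \cite{KT} it was shown to be of order $\rho^2$ in the dilute gas. Theorem~\ref{thm1} gives its sign in Fourier space at every state point:
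\begin{equation*}
S(k)\ \ge\ \frac1{1-\rho\widehat{fy}(k)}\qquad\text{for almost every }k .
\end{equation*}
Thus the PY formula, evaluated on the true cavity function, never overestimates the structure factor. This holds in the liquid, at coexistence and at a critical point alike. In all these states $c$ is bounded and tends to zero at infinity, even if $h$ does not.

Theorem~\ref{thm2} justifies the analysis of \cite{FW,ELHH}, in which the decay of $h$ is read off from the zeros of $1-\rho\hat c$. The justification covers all zeros with $\im k<2m$, so it includes the subleading terms. These are the terms needed to describe a change between monotone and oscillatory decay. Such a change occurs when two poles exchange their order or collide, and a collision produces the factor $r^\nu$ in \eqref{lead}. For this reason we do not claim that the poles are simple. We expect the width $2m$ to be optimal, with branch points at its edge coming from pairs of the slowest modes.

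Two questions remain. The first is to prove $m_h<2m$ for hard spheres throughout the range $z<z_{\rm spec}$. By Corollary~\ref{cor} this inequality is all that is missing for the asymptotics of $h$ itself. The second is to verify Definition~\ref{defmix} at higher densities, and in the condensed phase of a fluid with attraction. Wherever this is done, Theorem~\ref{thm2} applies without change.

\end{document}
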